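\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\om}{\tilde{\omega}}
\newcommand{\Zt}{\widetilde{Z}}
\newcommand{\univ}{\mathrm{univ}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
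\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Multiplicities of Serre weights]{Multiplicities of Serre weights for mod $p$ Hilbert modular forms: the totally ramified case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field of degree $e$ in which an odd prime $p$ is totally ramified. For a modular mod $p$ representation of $G_F$ satisfying the Taylor--Wiles hypothesis, we give a local formula for the multiplicity of every Serre weight at minimal level. We decide exactly when multiplicity one holds, and list all multiplicities when $e\le p-1$. For representations which are tame at $p$, we prove that the multiplicities grow exponentially with $e$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $p$ be an odd prime, let $F$ be a totally real field, and let $\rhobar:G_F\to\GL_2(\overline{\mathbb{F}}_p)$ be irreducible and modular. The weight part of Serre's conjecture describes the set $W(\rhobar)$ of weights in which $\rhobar$ is modular. It was formulated in \cite{BDJ} for $p$ unramified in $F$, and by Schein \cite{Sch} for $\rhobar$ tame above $p$. When $p$ is totally ramified, Gee and Savitt \cite{GS} proved Schein's conjecture apart from at most four weights. Under the Taylor--Wiles hypothesis, $W(\rhobar)$ is now known for every $F$ \cite{BLGG,GK,GLS}.

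These theorems say whether a space of mod $p$ eigenforms is nonzero. A finer question is to find its dimension $\mu(\sigma)$, for a weight $\sigma$, at minimal level. If $p$ is unramified and $\rhobar$ is generic above $p$, then $\mu(\sigma)\le1$, by the method of Diamond and Fujiwara \cite{Dia,BD,EGS}. Over $\mathbb{Q}$ multiplicity one can fail when $\rhobar$ is unramified at $p$ \cite{Wie}, and Calegari and Geraghty \cite[\S4]{CG} showed that the multiplicity is two in the scalar case.

In this paper we study the question for $p$ totally ramified, under the Taylor--Wiles hypothesis. We allow every weight $\sigma_{m,n}=\det^m\otimes\Sym^n$, and we make no tameness or genericity assumption. Let $e=[F:\mathbb{Q}]$. The \'etale $\varphi$-module of a suitable twist of $\rhobar$ at $p$ has a largest Frobenius-stable lattice, on which Frobenius has a cokernel of some length $s$. Put
\[ r=\frac{n+e-s}{p-1}. \]
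Suppose that $n\le p-2$ and that $\rhobar$ is not tr\`es ramifi\'ee. Then $\mu(\sigma_{m,n})=0$ unless $r$ is a nonnegative integer. In that case we express $\mu(\sigma_{m,n})$ through an explicit Koszul complex on an affine Schubert variety (Theorem \ref{thm:formula}). If $r=0$ the multiplicity is $0$, $1$ or $n+1$, according to a simple rule. If $r\ge1$, multiplicity one always fails, and
\[ (n+1)\,p^{\,r-2\lceil (r+n+1)/(p+1)\rceil}\le\mu(\sigma_{m,n})\le (n+1)\,p^r \]
(Theorem \ref{thm:values}). The upper bound is attained in an explicit range. We also prove that $\mu(\sigma_{m,p-1})=\mu(\sigma_{m,0})$. In the tr\`es ramifi\'ee case there is a single weight, and it has multiplicity one.

These results give every multiplicity when $e\le p-1$. For instance, a representation which is unramified and scalar at $p$ occurs in weight $\Sym^{p-1-e}$ with multiplicity $e+1$. A locally irreducible one can have multiplicity two already for $e=2$. In the tame setting of \cite{GS}, every $\sigma\in W(\rhobar)$ satisfies
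\[ \frac{e}{p+1}-5\le\log_p\mu(\sigma)\le\frac{e}{p-1}+2 . \]
For $e\ge p$ our formula is exact, but we evaluate it in closed form only in the cases listed in Theorem \ref{thm:values}. We do not determine the precise rate of growth.

The proof begins with an idea of Manning \cite{Man}: a self-dual patched module of rank one is a square root of the dualising module in a class group. We apply this on Kisin's resolution \cite{Kis} of a deformation ring. (That patched modules should come from self-dual sheaves on moduli spaces is part of the programme of \cite{EGH}.) The multiplicity becomes the number of generators of the module of sections of a line bundle.

The main work is to count these generators. The fibres of the resolution can be nonreduced and of large dimension, so the usual base change theorems do not apply. We compare the resolution with a family over a Schubert variety, and prove that all sections are generated by those coming from the Schubert variety. The tool is a form of Castelnuovo--Mumford regularity attached to a tilting bundle. Related descriptions of derived categories of Quot schemes, in characteristic zero, appear in \cite{MN}.

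The paper is arranged as follows. Section \ref{sec:notation} defines the multiplicities and the local invariants. Section \ref{sec:patching} recalls patching, and section \ref{sec:tame} passes to Kisin's resolution. The vanishing theorems are proved in section \ref{sec:vanishing} and applied in section \ref{sec:generators}. Section \ref{sec:steinberg} treats $n=p-1$, and section \ref{sec:main} contains the main theorems.

\section{Notation and assumptions}\label{sec:notation}
Let $p$ be odd, and let $F$ be totally real of degree $e$, with $(p)=\p^e$. Put $K=F_\p$, and fix a uniformiser $\pi$ with minimal polynomial $E(u)$. Let $k$ be a large finite field of characteristic $p$, and let $\OO=W(k)$. It will matter that $\OO$ is unramified. Write $\varepsilon$ for the cyclotomic character. Let $\om:G_K\to\OO^\times$ give the action on $\pi^{1/(p-1)}$, let $\omega$ be its reduction, and let $\omega_2$ be a fundamental character of niveau two. We follow the conventions of \cite{GS}, so $T_w$ is the trace of an arithmetic Frobenius.

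Throughout, $\rhobar:G_F\to\GL_2(k)$ is modular and $\rhobar|_{G_{F(\zeta_p)}}$ is absolutely irreducible. If $p=5$ we assume that this restriction does not have projective image $A_5$. We call $\rhobar$ \emph{tr\`es ramifi\'ee} if $\rhobar|_{G_K}$ is a twist of an extension of $1$ by $\overline\varepsilon$ whose Kummer class does not come from $\OO_K^\times\otimes k$.

\subsection{Minimal level}
We use a variant of the constructions of \cite[\S3.3]{BD} and \cite[\S6.5]{EGS}. Let $\psi$ be the Teichm\"uller lift of $\overline\varepsilon^{-1}\det\rhobar$. Global lifts will have determinant $\varepsilon\psi$.

If $e$ is even, let $\mathbf{B}$ be the totally definite quaternion algebra over $F$ which is split at all finite places. If $e$ is odd, let it ramify at one finite place $w_0$, whose Frobenius is a complex conjugation in the field cut out by $\rhobar\oplus\overline\varepsilon$. At $w_0$ we take $U_{w_0}=\mathbf{B}_{w_0}^\times$ and $V_{w_0}=\OO$, and we consider lifts which are extensions of $1$ by $\varepsilon$.

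At any other finite place $w\ne\p$ we consider minimally ramified lifts \cite[\S2.4.4]{CHT}. They have a common inertial type. Let $V_w$ be an $\OO$-lattice in the corresponding representation of $\GL_2(\OO_{F_w})$. Its reduction is irreducible \cite[\S3]{Sho}. Let $U_w$ be the Iwahori subgroup if the minimal lifts have nonzero monodromy, and $\GL_2(\OO_{F_w})$ otherwise.

All these local deformation rings are formally smooth over $\OO$. If $\Pi$ is an automorphic representation of $\mathbf{B}^\times$ whose Galois representation lifts $\rhobar$, then $(V_w\otimes\Pi_w)^{U_w}$ is a line if the lift has the prescribed form at $w$, and is zero otherwise.

For a representation $V$ of an open subgroup $U_\p\subset\GL_2(\OO_K)$, let $S(U_\p,V)$ be the space of functions
\[ f:\mathbf{B}^\times\backslash(\mathbf{B}\otimes\A_F^f)^\times\to V\otimes\bigotimes_{w\ne\p}V_w \]
with central character $\psi$ such that $f(gh)=h^{-1}f(g)$ for $h\in\prod_wU_w$. Let $\m$ be the maximal ideal attached to $\rhobar$ in the algebra generated by the $T_w$ at almost all places. We impose no Hecke operator at $\p$.

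\begin{defn}
For $0\le m\le p-2$ and $0\le n\le p-1$, the \emph{multiplicity} of $\sigma_{m,n}=\det^m\otimes\Sym^nk^2$ is
\[ \mu(\sigma_{m,n})=\dim_kS(\GL_2(\OO_K),\sigma_{m,n})[\m]. \]
\end{defn}

\subsection{Local invariants}
Let $K_\infty=K(\pi^{1/p^\infty})$ and $\rhobar_m=\rhobar|_{G_K}\otimes\omega^{-m}$. Let $(D,\Phi)$ be the \'etale $\varphi$-module over $k((u))$ attached contravariantly to $\rhobar_m|_{G_{K_\infty}}$. Thus $\varphi$ is $k$-linear, $\varphi(u)=u^p$, and $\Phi f=u^cf$ corresponds to $\omega^c$.

A sum of $\Phi$-stable lattices is $\Phi$-stable. Passing to a sublattice of colength one increases the valuation of $\det\Phi$ by $p-1$. Hence there is a largest $\Phi$-stable lattice $D^+\subset D$.

\begin{defn}\label{def:invariants}
Let $s$ be the valuation of $\det\Phi$ on $D^+$. For $0\le n\le p-2$ put
\[ r=\frac{n+e-s}{p-1},\qquad \kappa=\dim_k\ker\bigl(\Phi:D^+/uD^+\to D^+/u^{n+1}D^+\bigr). \]
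\end{defn}

The number $r$ is an integer exactly when $\det\rhobar|_{I_K}=\omega^{2m+n+e}$. Otherwise the central characters are incompatible and $\mu(\sigma_{m,n})=0$.

\begin{lem}\label{lem:tame}
Suppose that $\rhobar_m$ is semisimple. Write $\rhobar_m|_{I_K}$ as $\omega^a\oplus\omega^b$ with $0\le a,b\le p-2$, or as $\omega_2^{a+pb}\oplus\omega_2^{b+pa}$ with $0\le a,b\le p-1$ and $a\ne b$. Then $D^+$ has a basis in which $\Phi$ is diagonal, respectively antidiagonal, with entries in $k^\times u^a$ and $k^\times u^b$.
\end{lem}
\begin{proof}
The module $D$ has such a basis $f_1,f_2$. There are $\nu_1,\nu_2\in[0,1)$ for which $\nu(x_1f_1+x_2f_2)=\min_i(\val x_i+\nu_i)$ satisfies $\nu(\Phi x)=p\nu(x)$. They are $a/(p-1)$ and $b/(p-1)$ in the first case, and $(pa+b)/(p^2-1)$ and $(pb+a)/(p^2-1)$ in the second. So $D^+=\{\nu\ge0\}=\langle f_1,f_2\rangle$.
\end{proof}

\section{Patching}\label{sec:patching}
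Until section \ref{sec:steinberg} we assume that $n\le p-2$ and $r\in\Z$. Let $R$ be the framed deformation ring of $\rhobar_m$ for potentially Barsotti--Tate lifts of type $\om^n\oplus1$, with Hodge--Tate weights $\{0,1\}$ at each embedding. If $n>0$, let $\alpha\in R[1/p]$ be the eigenvalue of an arithmetic Frobenius on the $\om^n$-part of the Weil--Deligne representation. If $n=0$, put $\alpha=p$.

\begin{prop}\label{prop:patch}
There are a power series ring $(R_\infty,\m_\infty)$ over $R$ and a maximal Cohen--Macaulay $R_\infty$-module $M_\infty$ such that:
\begin{enumerate}
\item $M_\infty$ has rank one at each generic point of $\Spec R_\infty$;
\item $M_\infty\cong\Hom(M_\infty,\omega_{R_\infty})$;
\item $\alpha M_\infty\subset M_\infty$, and $\mu(\sigma_{m,n})=\dim_kM_\infty/(\m_\infty,\alpha)M_\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $I\subset\GL_2(\OO_K)$ be the upper Iwahori subgroup. Take $(U_\p,V)$ to be $(\GL_2(\OO_K),[\det]^m)$ if $n=0$. If $n>0$ take it to be $(I,[\det]^m[d]^n)$, where $d$ is the lower right entry. We apply the Taylor--Wiles--Kisin construction \cite[\S3]{Kis}, \cite[\S6]{EGS} to $S(U_\p,V)_\m$.

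The level need not be small. By \cite[Lemma 4.11]{DDT} there is a place $w_1$ of large residue characteristic, with $\mathbf{N}w_1\not\equiv1\pmod p$, at which the ratio of the Frobenius eigenvalues of $\rhobar$ is not $(\mathbf{N}w_1)^{\pm1}$. Imposing level $U_1(w_1)$ gives stabilisers of order prime to $p$. It replaces each localised space by two copies of itself, and the Gram matrix of the two degeneracy maps is invertible. So at our level, too, the localised spaces are exact in the coefficients, are free over the diamond operators, and carry perfect pairings.

By unramified twisting, $R$ is a power series ring in one variable over its fixed determinant quotient. After adjoining this variable, patching gives a maximal Cohen--Macaulay module $M_\infty$ with $M_\infty/\m_\infty M_\infty$ dual to $S(U_\p,V\otimes k)[\m]$.

By \cite[Theorem 1.1.1]{EGPZ}, $\rhobar$ has a lift lying on any prescribed components of the local deformation rings. A potentially semistable lift of parallel weight two is modular \cite[Th\'eor\`eme 3.2.2]{BD}. At the resulting point $R_\infty[1/p]$ is regular, so $M_\infty$ is locally free there. Its fibre is a line, by our choice of level. This proves (1).

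Twist the pairings by the Atkin--Lehner elements at the Taylor--Wiles places, and also at $\p$ if $n>0$. The Hecke and diamond operators are then self-adjoint. So each module being patched is isomorphic, as a Hecke module, to its dual over the ring of diamond operators. This passes to the limit, as in \cite{Man}, and gives (2).

For $n=0$, (3) is clear. For $n>0$, the weight $\sigma_{m,n}$ is the kernel of the standard intertwiner on $\Ind_I^{\GL_2(\OO_K)}V\otimes k$. Up to an Atkin--Lehner isomorphism, this intertwiner is the Hecke operator $V_\pi=[I\,\mathrm{diag}(1,\pi)\,I]$ (compare \cite[\S4]{GS}). So the forms of weight $\sigma_{m,n}$ are the kernel of $V_\pi$ on $S(I,V\otimes k)$. By local-global compatibility $V_\pi$ acts through a unit multiple of $\alpha$ at each finite level, and hence on $M_\infty$.
\end{proof}

A tr\`es ramifi\'ee representation has no tame potentially Barsotti--Tate lift \cite{CEGS1}, so in that case $\mu(\sigma_{m,n})=0$. Until section \ref{sec:steinberg} we assume that $\rhobar$ is not tr\`es ramifi\'ee.

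\section{Tame lifts}\label{sec:tame}
\subsection{Kisin's resolution}
Let $R^{\univ}$ be the pro-Artinian $\OO$-algebra of framed deformations of $\rhobar_m|_{G_{K_\infty}}$ whose determinant is an unramified twist of $\varepsilon\om^n$. For an algebra $B$ over an Artinian quotient of $R^{\univ}$, let $D_B$ be the associated $\varphi$-module over $B((u))$.

If $n>0$, a \emph{flag} in $D_B$ is a pair of lattices $uM\subset M'\subset M$ such that $\OO(1):=M/M'$ is invertible over $B$. If $n=0$, a flag is a single lattice $M$, and all conditions and factors involving $M'$ are to be omitted. Let $\widehat C$ be the functor of flags such that
\[ \Phi M\subset M,\qquad \Phi M'\subset u^nM',\qquad \det(\Phi|M)\in u^nE(u)B[[u]]^\times . \]
Choose a basis of $M$ with $M'=\langle f_1,uf_2\rangle$. The matrix of $\Phi$ is then $A\cdot\mathrm{diag}(u^n,1)$, where $A=(a_{ij})$ is integral, $\det A$ is $E(u)$ times a unit, and $u\mid a_{21}$ if $n>0$.

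For $n>0$, the values $t=a_{11}(0)$ and $t'=a_{22}(0)$ do not depend on the basis, and $tt'$ is $p$ times a unit. For $n=0$ put $t=t'=p$.

Put $K'=K(\pi^{1/(p-1)})$ and $v^{p-1}=u$. The module $\langle v^{-n}f_1,f_2\rangle$ over $B[[v]]$ is a Breuil--Kisin module for $K'$ with descent data of type $\om^n\oplus1$. This identifies $\widehat C$ with the usual moduli space of such modules satisfying the determinant condition. So $\widehat C$ is the completion of a projective scheme $C$ over a Noetherian quotient of $R^{\univ}$ \cite[\S2.1]{Kis}, \cite{CEGS1}.

\begin{lem}\label{lem:factorial}
The scheme $C$ is an $\OO$-flat local complete intersection, and it is locally factorial. The divisors $V(t)$ and $V(t')$ are normal. The same holds after adjoining formal variables to the base.
\end{lem}
\begin{proof}
Let $\mathcal I$ be the space of integral matrices, with $u\mid a_{21}$ if $n>0$. Bases and framings lift freely. So up to formal variables, the completed local rings of $C$ are those of the subscheme of $\mathcal I$ given by the $e$ equations $\det A\equiv0\pmod{E(u)}$. These involve only $A$ modulo $E(u)$. They are smooth in characteristic zero, since $\det A$ has simple zeros.

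Put $\varpi=u$ if $n=0$, and $\varpi=\left(\begin{smallmatrix}0&1\\u&0\end{smallmatrix}\right)$ if $n>0$. Modulo $p$, the coefficients of $\det A$ have independent differentials when $A\notin\varpi\mathcal I$. Hence the solutions in $\varpi^i\mathcal I\smallsetminus\varpi^{i+1}\mathcal I$ have codimension in $\mathcal I$ at least $4i+(e-2i)$ if $n=0$, and at least $2i+(e-i)$ if $n>0$. So $C$ is a flat local complete intersection, and its special fibre is normal if $n=0$. For $n>0$, the divisors $V(t)$ and $V(t')$ have the equations of that special fibre with $e-1$ in place of $e$.

At a point of the special fibre, the image of the differential of $\det$ is an ideal $(u^j)$. If $j=0$ the point is smooth. If $j=1$, the equations in degrees $1,\dots,e-1$ have independent differentials modulo $p$. Also $\det A(0)$ lies in the square of the maximal ideal. As $E$ is Eisenstein, the remaining equation is congruent to $p$ times a unit modulo this square. So the point is regular.

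If $j\ge2$, then $i\ge2$ for $n=0$ and $i\ge3$ for $n>0$. Thus $C$ is regular in codimension three. A complete intersection with this property is locally factorial \cite[XI, 3.14]{SGA2}.
\end{proof}

We use the following known facts.
\begin{itemize}
\item A two-dimensional mod $p$ representation of $G_K$ which is not tr\`es ramifi\'ee is determined, among such representations, by its restriction to $G_{K_\infty}$ \cite[Lemma 5.4.2]{GLS}. Restriction identifies the deformations which are flat over $K'$ with those of height at most one \cite[\S2.3]{CEGS1}. So $R$ is a quotient of $R^{\univ}$.
\item The scheme $C$ lies over $\Spec R$, and $C[1/p]\cong\Spec R[1/p]$ \cite[(2.4.8)]{Kis}, \cite{CEGS1}. Reducing a Breuil--Kisin module modulo $v$ gives its Dieudonn\'e module, so $t$ is a unit multiple of $\alpha$.
\item The ring $R/p$ is generically reduced \cite{CEGS2}.
\end{itemize}

\subsection{A square root of the canonical bundle}
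Let $X=V(t)\subset C$, and let $\KK$ be its scheme-theoretic fibre over the closed point of $\Spec R$. Put
\[ (N,e')=\begin{cases}(\varphi^*M,\ e)&\text{if }n=0,\\ (\varphi^*M+u^{-n-1}\varphi^*M',\ e-1)&\text{if }n>0.\end{cases} \]
Then $X$ classifies the flags in characteristic $p$ for which the linearisation of $\Phi$ maps $N$ to $M$ with determinant $u^{e'}$ times a unit. Put
\[ Q=M/\Phi N,\qquad \LL=\det Q\otimes\OO(-1). \]

If $g\in B((u))^\times$ and $\varphi(g)/g\in B[[u]]^\times$, then $g\in B[[u]]^\times$. So $\det D_B$ has a unique lattice on which $\Phi$ is $u^{n+e}$ times a unit. On $X$ this lattice is $\det M$, which is therefore pulled back from the base.

\begin{lem}\label{lem:canonical}
We have $\omega_X\cong\LL^2$.
\end{lem}
\begin{proof}
Forgetting the framing is a formally smooth map from the completion of $X$ to the stack of triples $(M,M',\Phi)$ as above (see \cite{PR}). Its relative tangent bundle is the adjoint representation, which is free. The tangent complex of the stack is
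\[ \mathfrak g\to\Hom(N,M)\to\Hom(\det N,\det M)/u^{e'} \]
in degrees $-1,0,1$. Here $\mathfrak g\subset\End M$ is the stabiliser of $M'$, and the first map is $y\mapsto y\Phi-\Phi\varphi(y)$. For large $c$ this maps $u^c\End M$ isomorphically onto $u^c(\End M)\Phi$, because $\varphi$ is contracting. Divide by this acyclic subcomplex.

The last term and $\End M/u^c$ have trivial determinant, and $\End M/\mathfrak g\cong\OO(2)$. Finally
\[ \Hom(N,M)/(\End M)\Phi\cong Q^\vee\otimes_{\OO_X[[u]]}M. \]
A change of basis $g$ of $M$ acts on this through commuting blocks, with determinant $\det g(0)^{e'}$. So its determinant is $(\det Q)^{-2}$. The tangent complex thus has determinant $\LL^{-2}$.
\end{proof}

Decompositions like the next one appear in \cite{Hel}.

\begin{lem}\label{lem:paving}
The reduced scheme $(\KK_{\bar k})_{\mathrm{red}}$ is paved by affine spaces.
\end{lem}
\begin{proof}
Suppose that $D_{\bar k}$ has a stable line $D_1$. Stratify the flags by their intersections with $D_1$. A stratum is an orbit of the group of elements $1+y$ with $y\in\Hom(D_{\bar k}/D_1,D_1)$. Since $(1+y)^{-1}\Phi(1+y)=\Phi+\Phi y-y\Phi$, the equations of $\KK$ on a stratum are affine linear.

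Suppose that $D_{\bar k}$ is irreducible, and let $\nu$ be as in Lemma \ref{lem:tame}. Its values lie in two classes modulo $\Z$, which are exchanged by multiplication by $p$. By the Bruhat decomposition, every flag has an adapted basis $f_1,f_2$ with the $\nu_i=\nu(f_i)$ in different classes. The flags with given $(\nu_1,\nu_2)$ form an affine space. The matrix $(c_{ij})$ of $\Phi$ satisfies
\[ \val c_{12}=p\nu_2-\nu_1,\qquad \val c_{21}=p\nu_1-\nu_2,\qquad \val c_{ii}>(p-1)\nu_i . \]
Put $j=n+1$ if $n>0$ and $j=0$ otherwise. The conditions defining $\KK$ are $\val c_{i1}\ge j$ and $\val c_{i2}\ge0$, with $\nu_1+\nu_2$ prescribed. The off-diagonal conditions give $\nu_2\ge0$ and $(p-1)\nu_1\ge pj/(p+1)>j-1$, so they imply the diagonal ones. Hence $\KK$ is a union of these affine spaces.
\end{proof}

Write $C_\infty$ and $X_\infty$ for the base changes to $R_\infty$.

\begin{prop}\label{prop:sections}
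There is a line bundle $\mathcal M$ on $C_\infty$ with $M_\infty\cong H^0(C_\infty,\mathcal M)$ and $\mathcal M|_{X_\infty}\cong\LL$.
\end{prop}
\begin{proof}
The ring $R_\infty$ is regular in codimension one. So $C_\infty\to\Spec R_\infty$ is an isomorphism over a regular open set $\mathcal U$ whose complement has codimension at least two.

No divisor of $C_\infty$ is contracted. Indeed, let $C^0$ be a connected component. If $V(t)\cap C^0$ is nonempty, it contains the closed fibre of $C^0$. It is then connected and normal, so irreducible. It maps onto the divisor of $t$ in $\Spec H^0(C^0,\OO)$, which is finite over $\Spec R_\infty$. The same holds for $t'$.

The sheaf $M_\infty|_{\mathcal U}$ is invertible. By Lemma \ref{lem:factorial} it extends to a line bundle $\mathcal M$. For reasons of depth, $M_\infty=H^0(\mathcal U,\mathcal M)=H^0(C_\infty,\mathcal M)$. Self-duality gives $\mathcal M^2\cong\omega_{C_\infty}$. As $X_\infty$ is a principal divisor, Lemma \ref{lem:canonical} shows that $\mathcal M|_{X_\infty}\otimes\LL^{-1}$ has order at most two.

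Enlarge $k$ so that the connected components of $\KK$ are geometrically connected. By Lemma \ref{lem:paving}, $H^1(\KK_{\bar k},\Z/2)=0$. By proper base change, an \'etale double cover of a component of $X_\infty$ is then given by the square root of a constant. The Kummer sequence shows that $\mathrm{Pic}(X_\infty)$ has no $2$-torsion.
\end{proof}

\section{Vanishing theorems}\label{sec:vanishing}
In this section $r$ is any nonnegative integer. Complexes are bounded above with coherent cohomology, and their tensor products and pullbacks are derived.

\subsection{Regularity on Schubert varieties}
Let $\Lambda$ be free of rank two over $k[[u]]$. Let $Z_r$ be the projective scheme of lattices $M\subset\Lambda$ with $\det M=u^r\det\Lambda$. Put $T=\Lambda/M$ and $L=\det T$. The residue of $u^{-r}x\wedge y$ is a perfect pairing on $\Lambda/u^r\Lambda$, and it gives
\begin{equation}\label{eq:dual} M/u^r\Lambda\cong T^\vee . \end{equation}

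Let $f:\Zt_r\to Z_r$ be the $\PP^1$-bundle of pairs $uM\subset M'\subset M$, and let $g:\Zt_r\to Z_{r+1}$ send a pair to $M'$. Put $T'=\Lambda/M'$ and $L'=\det T'=L(1)$.

Iterating gives a tower of $\PP^1$-bundles $B_r$, which classifies chains $\Lambda=M_0\supset\dots\supset M_r$, and a surjection $q:B_r\to Z_r$. For $\epsilon\in\Z^r$ put $\OO(\epsilon)=\bigotimes_i(M_{i-1}/M_i)^{\epsilon_i}$. The bundle $q^*\wedge^aT$ is an iterated extension of the $\OO(\epsilon)$ with $\epsilon\in\{0,1\}^r$ and $\sum\epsilon_i=a$.

\begin{lem}\label{lem:generate}
We have $Rg_*\OO=\OO$ and $Rq_*\OO=\OO$. If a complex $\G$ on $Z_r$ has $R\Gamma(\G\otimes\wedge^aT^\vee)=0$ for all $a$, then $\G=0$.
\end{lem}
\begin{proof}
The scheme $Z_{r+1}$ is the image of $B_{r+1}$. It is cut out by $r+1$ equations in a smooth Quot scheme of dimension $2r+2$. So it is irreducible and Cohen--Macaulay. The map $g$ is an isomorphism where $M'\not\subset u\Lambda$, so $\OO\to g_*\OO$ is injective.

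Now $\Zt_r$ lies in the bundle of lines in $u^{-1}M'/M'$ over $Z_{r+1}$. Its ideal is a quotient of two copies of the tautological line bundle, so has no higher direct images. Hence $Rg_*\OO=\OO$, and $Rq_*\OO=\OO$ follows by induction.

Multiplication by $u$ maps $M_{i-1}/M_i$ to $M_i/M_{i+1}$, and vanishes on the divisor $M_{i+1}=uM_{i-1}$. This divisor is ruled by varying $M_i$, and $q$ contracts the rulings. So we may exchange adjacent entries $(0,-1)$ for $(-1,0)$ without changing $Rq_*$, because the cokernel has degree $-1$ on the rulings. Thus for $\epsilon\in\{0,1\}^r$ the complex $C_a=R\Gamma(q^*\G\otimes\OO(-\epsilon))$ depends only on $a=\sum\epsilon_i$.

The complex $R\Gamma(\G\otimes\wedge^aT^\vee)$ is an iterated extension of copies of $C_a$. Considering its top cohomology, we get $C_a=0$. The $\OO(\epsilon)$ generate the derived category of the tower $B_r$. So $q^*\G=0$, and $\G=0$ by Nakayama's lemma.
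\end{proof}

\begin{defn}
A complex $\G$ on $Z_r$ is \emph{regular} if $H^i(\G\otimes\wedge^aT^\vee)=0$ for all $i>0$ and all $a$. A bundle on $Z_r$ (or $\Zt_r$) is \emph{positive} if it is a direct sum of tensor products of exterior powers of $T$ (or of $T$ and $T'$). Its \emph{decomposable} sections are the tensor products of wedge products of elements of $\Lambda$.
\end{defn}

Regularity is preserved by extensions and cones.

\begin{prop}\label{prop:regular}
For every $r$ the following hold.
\begin{enumerate}
\item Positive bundles on $Z_r$ are regular, and their sections are spanned by decomposable ones.
\item A regular complex is quasi-isomorphic to a complex of sums of the $\wedge^aT$ in degrees $\le0$. If $\G$ and $\mathcal H$ are regular, so is $\G\otimes\mathcal H$, and $H^0(\G)\otimes H^0(\mathcal H)\to H^0(\G\otimes\mathcal H)$ is surjective.
\item If $P$ is positive on $\Zt_r$, then $Rf_*P$ is regular, and $H^0(P)$ is spanned by decomposable sections.
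\item If $\G$ is regular on $Z_r$, then $Rg_*f^*\G$ and $Rg_*(f^*\G(1))$ are regular on $Z_{r+1}$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) is trivial for $r=0$. We assume it for $r$, and prove the other parts for $r$ and part (1) for $r+1$.

By (1) and Lemma \ref{lem:generate}, $\bigoplus_a\wedge^aT$ is a tilting generator. A regular complex corresponds to a complex of modules over its endomorphism ring in degrees $\le0$. A projective resolution gives the first claim of (2). The others follow by tensoring two resolutions and using (1).

Put $\widetilde T=\Lambda/uM$. It is an extension of $\Lambda/u\Lambda$ by $T$. So $\wedge^a\widetilde T$ is regular, and its sections are spanned by $\wedge^a\Lambda$. On $\Zt_r$ there are exact sequences
\begin{gather}
0\to\wedge^{a-1}T(1)\to\wedge^aT'\to\wedge^aT\to0,\label{eq:one}\\
0\to\wedge^{a-1}T'(-1)\to\wedge^a\widetilde T\to\wedge^aT'\to0.\label{eq:two}
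\end{gather}
Let $\mathcal C$ be the class of complexes $\mathcal H$ on $\Zt_r$ for which $Rf_*\mathcal H$ and $Rf_*(\mathcal H(-1))$ are regular. It contains $\OO$, and is stable under tensoring with pullbacks of regular complexes.

It is also stable under tensoring with $\wedge^aT'$. Indeed, \eqref{eq:one} shows that $Rf_*(\mathcal H\otimes\wedge^aT'(-1))$ is regular for all $a$. Then \eqref{eq:two} shows that $Rf_*(\mathcal H\otimes\wedge^aT')$ is regular. It also shows that $H^0(\mathcal H\otimes\wedge^a\widetilde T)$ surjects onto $H^0(\mathcal H\otimes\wedge^aT')$. Together with (2), this proves (3).

For $\mathcal H\in\mathcal C$ and $i\in\{0,1\}$ we have
\[ \mathcal H(i)\otimes\wedge^bT'^\vee\cong L^{-1}\otimes\mathcal H\otimes\wedge^{r+1-b}T'(i-1). \]
The pushforward by $f$ is $L^{-1}$ times a regular complex, so it has no cohomology in positive degrees. Hence $Rg_*(\mathcal H(i))$ is regular. This proves (4). Since $Rg_*\OO=\OO$, this and (3) prove (1) for $r+1$.
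\end{proof}

By (4) and induction, $Rq_*\OO(\epsilon)$ is regular for $\epsilon\in\{0,1\}^r$. By (2) it is therefore a globally generated sheaf in degree zero.

\subsection{Incidence varieties}
Let $\Lambda_2$ be another free module of rank two, let $r_2,e'\ge0$, and put $d=r+e'+r_2$. We let $Z_{r_2}$ classify lattices $N\supset\Lambda_2$, by means of $u^{r_2}N\subset\Lambda_2$. Write $T_2$ for its tautological bundle. By \eqref{eq:dual}, $N/\Lambda_2\cong T_2^\vee$.

Let $\A$ be the affine scheme of maps $A:\Lambda_2\to\Lambda$ whose determinant is $u^d$ times a unit. Everything below depends only on $A$ modulo a large power of $u$, so we may treat $\A$ as Noetherian. Define
\[ Y_2=\{(M,N,A):AN\subset M\}\subset Z_r\times Z_{r_2}\times\A. \]
The projection from $Y_2$ to $Z_r\times Z_{r_2}$ is locally a product, so it is flat.

\begin{prop}\label{prop:incidence}
The sheaf $L|_{Y_2}$ has a left resolution on $Z_r\times Z_{r_2}\times\A$ by sums of the bundles $\wedge^aT\otimes\wedge^bT_2$. The $\OO(\A)$-module $H^0(Y_2,L)$ is generated by $H^0(Z_r,L)$.
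\end{prop}
\begin{proof}
Let $W$ classify chains $\Lambda\supset M\supset N_1\supset N_2$ with successive determinants $u^r,u^{e'},u^{r_2}$. Let $\gamma:W\to Z_d$ be the map given by $N_2$. Then $Y_2\to\A$ is the base change of $\gamma$ by the flat map $A\mapsto A\Lambda_2$, and $T_2^\vee$ is the pullback of $N_1/N_2$.

By Lemma \ref{lem:generate}, the derived pushforward of $\OO$ along $B_d\to W$ is $\OO$. On $B_d$, the bundle $\wedge^{r-a}T\otimes\wedge^b(N_1/N_2)$ is an iterated extension of bundles $\OO(\epsilon)$ with $\epsilon\in\{0,1\}^d$. So it has no higher direct images on $Z_d$. As $\A$ is affine,
\[ H^i(Y_2,L\otimes\wedge^aT^\vee\otimes\wedge^bT_2^\vee)=0\qquad(i>0). \]
The sum of the $\wedge^aT\otimes\wedge^bT_2$ is a tilting generator on the product, by the K\"unneth formula and the proof of Lemma \ref{lem:generate}. This gives the resolution.

Finally, $\gamma_*L=q_*\OO(1^r,0^{d-r})$ is generated by its global sections, and these are $H^0(Z_r,L)$.
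\end{proof}

\section{Counting generators}\label{sec:generators}
We return to $D$. At a point of $\KK$, the lattice $M$ lies in $D^+$ with colength $r$. So $X$ is empty if $r<0$, and then $\mu(\sigma_{m,n})=0$. Assume that $r\ge0$.

For a lattice $\Lambda\subset D$, let $r(\Lambda)$ be $r$ plus the relative length of $\Lambda$ over $D^+$. If $r(\Lambda)\ge0$, let $Z(\Lambda)$ be the scheme of flags in $\Lambda$ of this colength. Thus $Z(\Lambda)$ is $Z_{r(\Lambda)}$ if $n=0$, and $\Zt_{r(\Lambda)}$ if $n>0$.

Suppose that $\Lambda\supset D^+$, and put $\Lambda_2=u^{pr(\Lambda)}\varphi^*\Lambda$. Then $\Phi$ is a point of $\A$, because $u^{r(\Lambda)}\Lambda\subset D^+$. Write $\mathfrak n\subset\OO(\A)$ for its ideal. Put $j=n+1$ if $n>0$ and $j=0$ otherwise. The lattice $N$ of section \ref{sec:tame} defines a map $Z(\Lambda)\to Z_{r_2}$, where $r_2=pr(\Lambda)+j$. From $\varphi^*\Lambda=\bigoplus_{i<p}u^i\otimes\Lambda$ we get
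\begin{equation}\label{eq:pullback} T_2|_{Z(\Lambda)}\cong T^{\oplus(p-j)}\oplus T'^{\oplus j}. \end{equation}

Let $Y(\Lambda)\subset Z(\Lambda)\times\A$ be defined by $AN\subset M$. Its fibre over $\Phi$ is $\KK\cap Z(\Lambda)$. Interpreting $\det Q$ as a relative determinant extends $\LL$ to all flags. By \eqref{eq:pullback}, up to a line from the base,
\[ \LL\cong L^{p-1-n}\otimes L'^{\,n}. \]
This is very ample on $Z(\Lambda)$. Put $P(\Lambda)=H^0(Y(\Lambda),\LL)$ and $\overline P(\Lambda)=P(\Lambda)/\mathfrak nP(\Lambda)$.

\begin{thm}\label{thm:generation}
The $\OO(\A)$-module $P(\Lambda)$ is generated by $H^0(Z(\Lambda),\LL)$. If $\G$ is regular on $Z_{r(\Lambda)}$ and $P$ is positive on $Z(\Lambda)$, then $H^i(Y(\Lambda),\G\otimes P)=0$ for $i>0$.
\end{thm}
\begin{proof}
Pull back the resolution of Proposition \ref{prop:incidence} to $Z(\Lambda)\times\A$. Since $Y_2$ is flat over the two Schubert varieties, we obtain a resolution $P_\bullet$ of $L|_{Y(\Lambda)}$. Its terms are positive, by \eqref{eq:pullback}. By Proposition \ref{prop:regular}, $L^{-1}\otimes\G\otimes P\otimes P_i$ has no cohomology in positive degrees. This proves the vanishing.

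The bundle $\LL\otimes L^{-1}$ is positive, because $n\le p-2$. So $H^0(P_0\otimes\LL\otimes L^{-1})$ surjects onto $P(\Lambda)$. The source is generated by decomposable sections. The decomposable sections of $P_0$ come from $Z_{r(\Lambda)}\times Z_{r_2}$. Hence $P(\Lambda)$ is generated by products of elements of $H^0(Y_2,L)$ and $H^0(Z(\Lambda),\LL\otimes L^{-1})$. Now apply the second part of Proposition \ref{prop:incidence}.
\end{proof}

\begin{lem}\label{lem:shrink}
Restriction gives an isomorphism $\overline P(\Lambda)\cong\overline P(D^+)$, and $\KK$ is a subscheme of $Z(D^+)$.
\end{lem}
\begin{proof}
Suppose that $\Lambda\ne D^+$, and write $c=r(\Lambda)$. Then $\Lambda$ is not $\Phi$-stable. Choose a sublattice $\Lambda_1$ of colength one containing $\Lambda\cap\Phi^{-1}\Lambda$, and a functional $\lambda_0:\Lambda\to k$ with kernel $\Lambda_1$. We can write $\lambda_0=\lambda\Phi$ for a functional $\lambda$ on $D/\Lambda$. It suffices to compare $\Lambda$ with $\Lambda_1$.

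By \eqref{eq:dual}, $\lambda_0$ gives an exact sequence on $Z_c$:
\[ 0\to\mathcal J\to T^\vee\xrightarrow{\lambda_0}\OO\to\OO_{\{M\subset\Lambda_1\}}\to0. \]
We claim that $\mathcal J\otimes L$ is regular. After twisting by $L$, the middle map is the wedge product $\wedge^{c-1}T\to L$ with an element of $u^{c-1}\Lambda$. On $\Zt_{c-1}$ this element lies in $\OO(1)\subset T'$. So there the map is the surjection in \eqref{eq:one}, followed by a nonzero map of line bundles. Hence $\mathcal J\otimes L=g_*(\wedge^{c-2}T(1))$, and the claim follows from Proposition \ref{prop:regular}(4).

Pull the sequence back by the flat map $Y(\Lambda)\to Z_c$. By Theorem \ref{thm:generation} we obtain an exact sequence
\[ H^0(Y(\Lambda),T^\vee\otimes\LL)\xrightarrow{\lambda_0}P(\Lambda)\to P(\Lambda_1)\to0. \]
Regard $A$ as a semilinear operator. On $Y(\Lambda)$ it preserves $M\subset\Lambda$, so $\lambda A$ kills $M$. Thus $\lambda_0$ agrees there with $\lambda(\Phi-A)$, which is a functional on $\Lambda/u^c\Lambda$ with values in $\mathfrak n$. So the first map has image in $\mathfrak nP(\Lambda)$, and $\lambda_0$ vanishes on the fibre over $\Phi$.
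\end{proof}

\begin{prop}\label{prop:compare}
We have $H^1(X,\LL)=0$ and $H^0(X,\LL)\otimes_Rk\cong\overline P(D^+)$. Consequently
\[ \mu(\sigma_{m,n})=\dim_k\overline P(D^+). \]
\end{prop}
\begin{proof}
Let $S$ pro-represent deformations $A\in\A$ of $\Phi$, together with a framing of the associated representation of $G_{K_\infty}$. It is a power series ring, in infinitely many variables, over a completed local ring of a Noetherian truncation of $\A$. Let $\widehat Y$ be the base change of $Y(\Lambda)$ to $\operatorname{Spf}S$. By the theorem on formal functions, $H^1(\widehat Y,\LL)=0$ and $H^0(\widehat Y,\LL)=P(\Lambda)\widehat\otimes S$.

The moduli descriptions give a local map $R^{\univ}\to S$, covered by a map from $\widehat Y$ to the completion of $X$. Pullback induces
\[ \beta:H^0(X,\LL)\otimes_Rk\to\overline P(\Lambda). \]

This map is surjective. Indeed, over an Artinian quotient $B$ of $R^{\univ}/p$, consider the sections of $\LL$ on the ind-scheme of all flags in $D_B$ with the prescribed determinant. A choice of basis identifies this ind-scheme and line bundle with constant ones. So these sections form a pro-free $B$-module, compatibly with base change. Every section on $Z(\Lambda)$ extends to the ind-scheme, since decomposable sections extend to larger lattices. It therefore lifts to a compatible system of sections over the rings $B$. Restricting to $X$ gives a preimage of its class in $\overline P(\Lambda)$. These classes span, by Theorem \ref{thm:generation}.

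Now put $R_i=R/(p,\m_R^i)$ and $X_i=X\otimes_RR_i$. Lift a basis of $D$ to $D_{R_i}$, compatibly with the distinguished lattice in the determinant. If $\Lambda$ is large enough, Frobenius defines a point of $\A(R_i)$, and $X_i\subset Z(\Lambda)\otimes R_i$. So the inclusion $X_i\to X$ factors through $\widehat Y$, over a map $S\to R_i$. Hence $H^1(X,\LL)\to H^1(X_i,\LL)$ is zero for all $i$, and $H^1(X,\LL)=0$.

Use the theorem on formal functions to choose $i_0$ such that the kernel of $H^0(X,\LL)\to H^0(X_{i_0},\LL)$ lies in $\m_RH^0(X,\LL)$. Then choose $i\ge i_0$ such that $H^0(X_i,\LL)$ and $H^0(X,\LL)$ have the same image in $H^0(X_{i_0},\LL)$. Take $\Lambda$ large for this $i$. A section killed by $\beta$ restricts into $\m_RH^0(X_i,\LL)$, so it lies in $\m_RH^0(X,\LL)$. Thus $\beta$ is bijective for large $\Lambda$, and Lemma \ref{lem:shrink} applies.

Finally, $H^1(C_\infty,\mathcal M)/t$ embeds in $H^1(X_\infty,\LL)=0$. By Nakayama's lemma, $H^1(\mathcal M)$ vanishes on each connected component where $t$ is not a unit. So $M_\infty/tM_\infty=H^0(X_\infty,\LL)$. The last claim follows from Proposition \ref{prop:patch}(3).
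\end{proof}

\section{Steinberg weights}\label{sec:steinberg}
We now allow $\rhobar$ to be tr\`es ramifi\'ee.

\begin{prop}\label{prop:steinberg}
The difference $\mu(\sigma_{m,p-1})-\mu(\sigma_{m,0})$ is $1$ if $\rhobar$ is tr\`es ramifi\'ee and $\rhobar_m$ has an unramified quotient character. Otherwise it is $0$.
\end{prop}
\begin{proof}
We write the proof for $m=0$. In general one inserts the character $[\det]^m$ at $\p$ throughout. We may assume that $\psi$ is unramified at $\p$, and we fix determinants. Let $R^\square_\infty$ be the unrestricted local lifting ring with the patching variables adjoined.

The degeneracy map $S(\GL_2(\OO_K),k)_\m^2\to S(I,k)_\m$ is injective. Indeed, a form in its kernel is invariant under $\mathrm{SL}_2(K)$, and so is Eisenstein by strong approximation. Patching both levels gives a surjection $\delta:M^I_\infty\to M_\infty^2$ of self-dual Cohen--Macaulay modules of the same dimension. Since $\Ind_I^{\GL_2(\OO_K)}k=\sigma_{0,0}\oplus\sigma_{0,p-1}$, we must find the difference between their numbers of generators over $R_\infty^\square$.

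Let $U=[I\,\mathrm{diag}(\pi,1)\,I]$ and $x=U^2-\psi(\pi)$. The kernel of $\delta$ is killed by $x$. So it suffices to consider the localisation $\delta:M^\flat\to M_0^\flat$ at each maximal ideal of $R^\square_\infty[U]$ containing $x$. The operator $U$ is self-adjoint for the pairing twisted by the Atkin--Lehner element. Ordinary stabilisation multiplies the pairing by $U^{-3}(U^2-\psi(\pi))(U^2-p\psi(\pi))$. So, after scaling by a unit, the transpose of $\delta$ satisfies $\delta\delta^*=x$.

Let $\Omega\subset\PP^1_{R^\square_\infty}$ classify stable lines whose quotient is an unramified character $\lambda$, with $\lambda(\mathrm{Frob})$ lifting the given residue of $U$. Put $U=\lambda(\mathrm{Frob})$ on $\Omega$. By local-global compatibility, $M^\flat$ is a module over the image of $R^\square_\infty[U]$ in $H^0(\Omega,\OO)$.

By local duality, the cocycles with values in $\varepsilon\psi\lambda^{-2}$ are universally the kernel of a map $(x,0,\dots,0):\OO[[x]]^{e+2}\to\OO[[x]]$. So $\Omega$ is locally given by $xy=0$ in a formally smooth scheme. It is the union of two regular schemes, the crystalline component $\Omega_0=V(y)$ and the semistable component $\Omega_1=V(x)$. At a closed point, $y$ is the cup product of the extension class with the unramified class. It is therefore nonzero exactly in the tr\`es ramifi\'ee case. As in Proposition \ref{prop:patch}, $M^\flat$ has rank one on both components, and $M_0^\flat$ has rank one on $\Omega_0$.

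The map $\Omega\to\Spec R^\square_\infty[U]$ is a closed immersion away from the locus where the representation is scalar. That locus has codimension at least $e+3\ge4$ in $\Omega$. We claim that $M^\flat$ is invertible away from it. This is clear outside $\Omega_1$. For a local section $z$, the element $xz-\delta^*\delta z$ lies in $\ker\delta$ and is killed by $y$, so it is zero. Hence $M^\flat/x$ is the cokernel of $\delta^*$, which is dual to $\ker\delta$. It is maximal Cohen--Macaulay of rank one on the regular scheme $\Omega_1$. So $M^\flat$ is locally cyclic and faithful, as claimed.

Local complete intersections of dimension at least four are parafactorial \cite[XI, 3.13]{SGA2}. So there is a line bundle $\mathcal N$ on $\Omega$ with
\[ M^\flat=H^0(\Omega,\mathcal N),\qquad M_0^\flat=H^0(\Omega_0,\mathcal N). \]

Suppose that $\Omega$ is nonempty and $\rhobar|_{G_K}$ is not scalar. Then the two numbers of generators are the lengths of the closed fibres of $\Omega$ and $\Omega_0$. Unless $\overline\varepsilon=1$ on $G_K$ and $\rhobar|_{G_K}$ is unramified, the first fibre is a reduced point. It lies on $\Omega_0$ exactly when $\rhobar$ is not tr\`es ramifi\'ee. In the remaining case the fibres are equal, because the unramified points of $\Omega$ modulo $p$ form a smooth subscheme on which $x$ is not identically zero.

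Suppose that $\Omega$ is nonempty and $\rhobar|_{G_K}$ is scalar. Both closed fibres are $\PP^1$. The normal bundle of this curve in $\Omega_0$ has degree $-2(e+1)$, so $\omega_{\Omega_0}$ has degree $2e$. By self-duality $\mathcal N$ has degree $e$. Line bundles on $\Omega$ extend to the ambient $\PP^1$, since the obstructions lie in $H^2$ of a curve. Thus $\mathcal N=\OO(e)$. The ideal of $\Omega$ is generated in degrees at most two, so its twist by $\OO(e)$ has no $H^1$. Hence both modules are generated by $e+1$ elements. Both surject onto $H^0(\PP^1_k,\OO(e))$, so neither needs fewer.
\end{proof}

\section{The main theorems}\label{sec:main}
We keep the hypotheses of section \ref{sec:notation}. Thus $p$ is odd and totally ramified in $F$, and $\rhobar$ is modular and satisfies the Taylor--Wiles hypothesis. The numbers $r$ and $\kappa$ are those of Definition \ref{def:invariants}. If $r\in\Z_{\ge0}$, then $\Phi$ defines a section of the vector bundle
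\[ \mathcal E=\Hom(u^{pr}\varphi^*D^+,D^+)/\Hom(N,M) \]
on $Z(D^+)$, where homomorphisms are linear over $k[[u]]$. Let $\mathrm{Kos}(\Phi)$ be its Koszul complex, with $\wedge^i\mathcal E^\vee$ in degree $-i$.

\begin{thm}\label{thm:formula}
If $\rhobar$ is tr\`es ramifi\'ee, then $\mu(\sigma_{m,p-1})=1$ for the unique $m$ such that $\rhobar_m$ has an unramified quotient character, and all other multiplicities vanish.

Otherwise $\mu(\sigma_{m,p-1})=\mu(\sigma_{m,0})$. For $n\le p-2$ we have $\mu(\sigma_{m,n})=0$ unless $r\in\Z_{\ge0}$, and then
\[ \mu(\sigma_{m,n})=\dim_k\mathbb H^0\bigl(Z(D^+),\ \mathrm{Kos}(\Phi)\otimes L^{p-1-n}\otimes L'^{\,n}\bigr). \]
\end{thm}
\begin{proof}
Only the formula remains to be proved. Let $H$ be the space $\Hom(u^{pr}\varphi^*D^+,D^+)$, truncated modulo a large power of $u$. The tautological section of $\mathcal E$ on $Z(D^+)\times H$ is regular. Its zero scheme is the total space of $\Hom(N,M)$.

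Near the fibre over $\Phi$, the scheme $Y(D^+)$ is cut out in this total space by $e'$ coefficients of $\det A$. These are functions on $H$ vanishing at $\Phi$. They form a regular sequence on the total space, by the proof of Lemma \ref{lem:factorial}. Hence
\[ R\Gamma(Y(D^+),\LL)\otimes^{\mathbf L}_{\OO(H)}k\cong R\Gamma(\mathrm{Kos}(\Phi)\otimes\LL)\otimes\bigoplus_i(\wedge^ik^{e'})[i]. \]
By Theorem \ref{thm:generation} the left side lies in degrees $\le0$, and its $H^0$ is $\overline P(D^+)$. The same then holds for the first factor on the right. Now apply Proposition \ref{prop:compare}.
\end{proof}

\begin{thm}\label{thm:values}
Suppose that $\rhobar$ is not tr\`es ramifi\'ee, that $n\le p-2$, and that $r\in\Z_{\ge0}$. Write $\mu=\mu(\sigma_{m,n})$ and $h=\lceil(r+n+1)/(p+1)\rceil$.
\begin{enumerate}
\item We have $(n+1)p^{r-2h}\le\mu\le(n+1)p^r$. If $\Phi D^+\subset u^{r+n+1}D^+$, then $\mu=(n+1)p^r$.
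\item If $r=0$, then $\mu$ is $0$, $1$ or $n+1$ according as $\kappa$ is $0$, $1$ or $2$.
\item If $r\ge1$, then $\mu\ge2$.
\item If $r=1$ and $\kappa=0$, then $\mu=p-n$ if $\Phi$ is scalar on $D^+/uD^+$, and $\mu=2$ otherwise.
\end{enumerate}
If $e\le p-1$, then either (2) or (4) applies.
\end{thm}
\begin{proof}
We use the maps
\begin{equation}\label{eq:sandwich} H^0(Z(D^+),\LL)\twoheadrightarrow\overline P(D^+)\to H^0(\KK,\LL). \end{equation}
If $\KK$ is finite, then $Y(D^+)\to\A$ is finite near $\Phi$, so $\mu$ is the length of $\KK$.

(1) Let the $i$th step of a chain in $B_r$ be killed by $u-z_i$ instead of $u$. This deforms $B_r$ to $(\PP^1)^r$, so $\chi(\OO(\epsilon))=\prod(\epsilon_i+1)$. Positive bundles have no higher cohomology, so
\[ h^0(Z(\Lambda),\LL)=(n+1)p^{r(\Lambda)}. \]
This gives the upper bound.

If $Z(u^cD^+)\subset\KK$, then $\overline P(D^+)$ surjects onto $H^0(Z(u^cD^+),\LL)$, because decomposable sections extend. On $Z(u^cD^+)$ we have $u^{r-c}D^+\subset M\subset u^cD^+$. So $\Phi M\subset u^{n+1}M$ as soon as $u^{pc}\Phi D^+\subset u^{r-c+n+1}D^+$. This holds for $c=h$, and for $c=0$ under the stated hypothesis. This proves the equality, and the lower bound when $r\ge2h$. If $1\le r<2h$, the lower bound is less than $1$ and follows from (3). For $r=0$ the bound is to be read as its integer part, which is $0$.

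(2) If $n=0$, then $\KK=Z(D^+)$ is a point and $\kappa\ge1$. If $n>0$, then $Z(D^+)$ is the space of lines in $D^+/uD^+$. The scheme $\KK$ is the linear subspace given by the kernel in Definition \ref{def:invariants}. The result follows from \eqref{eq:sandwich}.

(3) Since $\LL$ is very ample, it suffices to show that $\KK$ is neither empty nor a single reduced geometric point.

If $r=2c+1$, put $\Lambda=u^cD^+$. Take $M'=u\Lambda$, and let $M/u\Lambda$ be any $\Phi$-stable line in $\Lambda/u\Lambda$. These flags lie in $\KK$. They form either $\PP^1$ or a scheme of length two.

If $r=2c>0$, put $\Lambda=u^{c-1}D^+$. Every flag with $M=u\Lambda$ lies in $\KK$. This gives a $\PP^1$ if $n>0$, so suppose that $n=0$. If $\Phi$ is singular on $\Lambda/u\Lambda$, choose a nonzero constant nilpotent matrix $y$ with image in its kernel. Then $(u+\eta y)\Lambda$, with $\eta^2=0$, is a nonzero tangent vector to $\KK$. If $\Phi$ is invertible on $\Lambda/u\Lambda$, it has a primitive eigenvector $f$ over $\bar k$. Then $\langle f\rangle+u^2\Lambda$ is a second point.

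(4) Put $\Lambda=D^+$. If $n>0$, the conditions $\Phi M'\subset u^{n+1}\Lambda$ and $\kappa=0$ force $M'=u\Lambda$. So for all $n$, $\KK$ is the scheme of stable lines in $\Lambda/u\Lambda$. It has length two unless $\Phi$ is scalar. In the scalar case it is $\PP^1$, and \eqref{eq:sandwich} gives $\mu\ge p-n$.

For $n=0$ the reverse inequality is in (1), so let $n>0$. As $\kappa=0$, every functional on $\Lambda/u\Lambda$ is $\lambda\Phi$ for some $\lambda$ killing $u^{n+1}\Lambda$. On $Y(\Lambda)$ it agrees on $M'/u^2\Lambda$ with $\lambda(\Phi-A)$. By \eqref{eq:dual}, the sections of $T'$ given by $u\Lambda$ therefore vanish modulo $\mathfrak n$. So modulo $\mathfrak n$ the decomposable sections of $L'$ are multiples of a single one. Hence $\mu\le h^0(\PP^1,L^{p-1-n})=p-n$.

Finally, let $e\le p-1$. Then $r\le1$. If $r=1$ we have $s\le n$, which forces $\kappa=0$.
\end{proof}

\begin{cor}\label{cor:one}
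Suppose that $\rhobar$ is not tr\`es ramifi\'ee and $n\le p-2$. Then $\mu(\sigma_{m,n})=1$ if and only if $s=n+e$ and either $n=0$ or $\kappa=1$.
\end{cor}

\begin{rem}\label{rem:weights}
We have $\mu(\sigma)>0$ if and only if $\sigma\in W(\rhobar)$. For one direction, shrink the level until it acts trivially on the $V_w$. Conversely, let $\sigma_{m,n}\in W(\rhobar)$ with $n\le p-2$. Lifting an eigenform gives a point of $R$ at which $\alpha$ is not a unit. So $\KK$ is nonempty, and $\mu(\sigma_{m,n})>0$ by \eqref{eq:sandwich}. For $n=p-1$ one obtains a semistable lift of $\rhobar_m$. Then either $\rhobar_m$ has a Barsotti--Tate lift, or it is tr\`es ramifi\'ee with unramified quotient, and Proposition \ref{prop:steinberg} applies.
\end{rem}

We end with the setting of \cite{GS}. By Theorem \ref{thm:formula} it is enough to consider $n\le p-2$.

\begin{cor}\label{cor:tame}
Suppose that $\rhobar|_{G_K}$ is semisimple and $n\le p-2$. Let $a,b$ be as in Lemma \ref{lem:tame}, so that $r=(n+e-a-b)/(p-1)$.
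\begin{enumerate}
\item If $e\le p-1$, then
\[ \mu(\sigma_{m,n})=\begin{cases}
1&\text{if $r=0$ and $\min(a,b)\le n<\max(a,b)$,}\\
n+1&\text{if $r=0$ and $n<\min(a,b)$,}\\
p-n&\text{if $r=1$, and $ab\ne0$ or $\rhobar|_{G_K}$ is scalar,}\\
2&\text{in the other cases with $r=1$,}\\
0&\text{otherwise.}
\end{cases} \]
\item For any $e$, if $r\in\Z_{\ge0}$ and $\min(a,b)>r+n$, then $\mu(\sigma_{m,n})=(n+1)p^r$.
\item If $e\ge2p-2$, no weight has multiplicity one.
\item For any $e$, every $\sigma\in W(\rhobar)$ satisfies
\[ p^{\,e/(p+1)-5}\le\mu(\sigma)\le p^{\,e/(p-1)+2}. \]
\end{enumerate}
\end{cor}
\begin{proof}
By Lemma \ref{lem:tame}, $s=a+b\le2p-3$, and $\kappa$ counts those of $a,b$ which exceed $n$. So (1), (2) and (3) follow from Theorem \ref{thm:values}.

For (4), we have $r<e/(p-1)+1$ and $n+1<p$, which gives the upper bound. Also
\[ r-2h\ge\frac{(p-1)r-2n-2-2p}{p+1}\ge\frac{e-5p+3}{p+1}>\frac{e}{p+1}-5. \]
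If $r\ge2h$, the lower bound follows from Theorem \ref{thm:values}(1). Otherwise it follows from $\mu(\sigma)\ge1$, which holds by Remark \ref{rem:weights}.
\end{proof}

\end{document}
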